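\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\mathrm{md}}
\newcommand{\di}{\mathrm{d}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Corners that always scatter electromagnetic waves, and corners that do not}
\author{Claude}
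\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fixed frequency scattering for Maxwell's equations from a penetrable medium with a corner. No condition is placed on the incident wave. We show that a cone with an arbitrary cross-section scatters every incident wave at every frequency, for all but countably many of its apertures. This holds for dielectric media, and for media where both the permittivity and the permeability jump. For the latter we determine exactly which circular and polyhedral cones always scatter. Exceptions occur also without magnetic contrast, which is unlike the acoustic case: for a dense set of apertures there is a convex isotropic dielectric body with a circular conical tip that does not scatter a certain Herglotz wave. The proofs use determinants of vector spherical harmonics and an analytic deformation of the cone.
\end{abstract}

\maketitle
\tableofcontents

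\section{Introduction}

\noindent
An electromagnetic wave that meets a penetrable body is normally scattered, and the far-field pattern of the scattered wave is what imaging methods use to find the body \cite{CK}. Some bodies let a particular wave pass without any trace at infinity. For acoustic and quantum waves, Bl{\aa}sten, P\"aiv\"arinta and Sylvester \cite{BPS} discovered that a right corner rules this out for all incident waves and all frequencies. The same is now known for edges and circular cones \cite{PSV,EH,SS2}, and Bl{\aa}sten and Pohjola \cite{BP} proved it for generic star-shaped cones. Free boundary methods handle more general singularities when the incident wave does not vanish at the point in question \cite{CV,SS1,CVX}. See \cite{CV2} for a recent survey, and \cite{KSS} for elastic waves.

Much less is known for Maxwell's equations. Liu and Xiao \cite{LX} showed that a right corner scatters all incident fields outside of an exceptional class, and left that class undecided. Bl{\aa}sten, Liu and Xiao \cite{BLX} treated polyhedral corners, and Diao, Fei, Liu and Yang \cite{DFLY} conical ones. Under regularity assumptions on the fields, their conclusion is that a wave which is not scattered has to vanish at the vertex. This leaves out the waves that do vanish there. As far as we know, no corner has been shown to scatter \emph{every} electromagnetic wave. The question whether corners always scatter for Maxwell's equations is the subject of this paper. The answer turns out to be yes for almost all corners, and no for some of the most symmetric ones.

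\medskip
\noindent
We first fix the terminology. Section~\ref{sec_prelim} has further details. At a frequency $\omega>0$ the total field solves
\begin{equation}\label{eq_Maxwell}
\curl E=i\omega\mu H,\qquad \curl H=-i\omega\eps E .
\end{equation}
A \emph{medium} consists of a compact set $D\subset\R^3$ with connected complement, and of functions $\eps,\mu\in L^\infty(\R^3;\C)$ that equal $1$ outside of $D$. An \emph{incident wave} is a non-zero solution of \eqref{eq_Maxwell} with $\eps=\mu=1$ in a connected neighbourhood of $D$. By a \emph{cone} we mean a measurable set $C\subset\R^3$, invariant under positive dilations, such that both $C$ and its complement have positive measure.

\begin{definition}\label{def_corner}
A medium \emph{has the corner} $C$ if $\chi_{D/r}\to\chi_C$ in $L^1_{\mathrm{loc}}(\R^3)$ as $r\to0$, and the restrictions of $\eps$ and $\mu$ to $D$ have non-zero limits $\eps_*$ and $\mu_*$ at the origin. The corner is
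\begin{enumerate}[(i)]
\item \emph{dielectric} if $\eps_*\neq1$ and $\mu=1$ near the origin,
\item \emph{magnetodielectric} if $\eps_*\neq1$ and $\mu_*\neq1$.
\end{enumerate}
We say that $C$ \emph{always scatters} as a corner of one of these types if every medium with such a corner produces a non-zero far-field for every incident wave and every $\omega>0$.
\end{definition}

\noindent
The definition allows curved corners and conducting media, and asks for continuity of the coefficients at the vertex only.

To vary the aperture of a cone, let $\Phi\colon\R^2\to\Sp$ be one of the two maps
\[
\Phi(y)=\frac{(y,1)}{\sqrt{1+|y|^2}},\qquad \Phi(y)=\frac{(y,\,1-|y|^2/4)}{1+|y|^2/4}.
\]
For a compact set $K\subset\R^2$ of positive area and $t>0$ we put
\begin{equation}\label{eq_Ct}
C_t=\{r\,\Phi(ty)\;:\;r>0,\ y\in K\}.
\end{equation}
The first map gives the cones with the flat cross-sections $tK$, so it preserves convexity and takes polygons to pyramids. The second one also reaches cones that lie in no half-space. Our main result follows from Theorem~\ref{thm_adm}, Lemma~\ref{lem_complement} and Proposition~\ref{prop_deform}.

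\begin{theorem}\label{thm_main}
Let $K\subset\R^2$ be any compact set of positive area. There is a countable set $\mathcal Z\subset(0,\infty)$, depending only on $K$ and $\Phi$, with the following property. If $t\notin\mathcal Z$, then the cone $C_t$ and its complement always scatter, both as dielectric and as magnetodielectric corners.
\end{theorem}

\noindent
More can be said about the classical shapes. A \emph{circular cone} is a set $\{\vartheta<\vartheta_0\}$ in spherical coordinates, where $0<\vartheta_0<\pi$. A \emph{polyhedral cone} is an open cone whose intersection with $\Sp$ is bounded by a simple closed curve made of finitely many arcs of great circles. Its \emph{reflection group} is generated by the reflections in the planes of its faces.

\begin{theorem}\label{thm_classical}
\begin{enumerate}[(i)]
\item A circular cone always scatters as a magnetodielectric corner if and only if none of the functions $\vartheta\mapsto P_\ell^k(\cos\vartheta)$, where $\ell\geq1$ and $0\leq k\leq\ell$, has a zero or a critical point at $\vartheta_0$.
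\item A polyhedral cone always scatters as a magnetodielectric corner if and only if its reflection group is dense in $O(3)$.
\item A circular cone always scatters as a corner of either type if $\cos\vartheta_0$ is transcendental.
\end{enumerate}
\end{theorem}

\noindent
In acoustics a convex circular cone always scatters, whatever its aperture \cite{EH,BP}. One might therefore expect the exceptional set to disappear for dielectric media. It does not.

\begin{theorem}\label{thm_invisible}
Let $\omega>0$.
\begin{enumerate}[(i)]
\item Let $\ell\geq50$, and let $\vartheta_0\in(0,\pi/2)$ satisfy $P_\ell'(\cos\vartheta_0)=0$. There are $R>0$ and a positive radial Lipschitz function $\eps$ on the convex body $D=\{\vartheta\leq\vartheta_0,\ |x|\leq R\}$, with $\eps(0)\neq1$, such that the medium with this permittivity and with $\mu\equiv1$ in $\R^3$ does not scatter a certain Herglotz wave. These angles $\vartheta_0$ are dense in $(0,\pi/2)$.
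\item Every polyhedral cone with a finite reflection group is the dielectric corner of a medium with positive $\eps$ and $\mu$ that does not scatter a certain Herglotz wave.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (ii) applies to the right corner, so for this corner some exceptional class of waves, as in \cite{LX}, cannot be avoided. For dielectric corners we do not determine the exceptional circular and polyhedral cones exactly. We also do not treat media with $\mu_*=1$ for which $\mu$ differs from $1$ arbitrarily close to the vertex.
\end{remark}

\noindent
The main idea of the proof of Theorem~\ref{thm_main} comes from \cite{BP}. There a cone is shown to always scatter if certain determinants are non-zero. Their entries are integrals, over the cross-section, of products of spherical harmonics of degrees $N$ and $N+2$. The determinants are evaluated for circular cones, and their analyticity under a deformation of the cone does the rest. We find vector valued determinants that play the same role for Maxwell's equations.

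Two steps of \cite{BP} have to be replaced. Firstly, the jump is now in the principal part of the equations. Instead of complex geometrical optics solutions we use a blow-up at the vertex, with a compactness argument modelled on the scalar one of Salo and Shahgholian \cite{SS2}. Secondly, the determinants of circular cones do have zeros here. We deform the cone to a ray instead, and in this limit the determinants become Gram determinants. This is why the cross-section can be arbitrary. Passing to the lowest order Taylor terms of a space of functions, as we do in this step, is a device known from interpolation theory \cite{dBR}.

The exceptions in Theorem~\ref{thm_classical} come from media with $\eps\mu=1$. They are the electromagnetic version of known scalar examples built from Dirichlet and Neumann eigenfunctions, see \cite{CX,CHLX}. In Theorem~\ref{thm_invisible} the wave speeds on the two sides of the vertex differ, and its first part requires solving a nonlinear boundary value problem for $\eps$.

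\bigskip
\noindent
Section~\ref{sec_prelim} collects notation and an estimate for vector fields. Section~\ref{sec_limit} carries out the blow-up. In Section~\ref{sec_adm} we define admissible cones and show that they always scatter. Circular and polyhedral cones are the topic of Section~\ref{sec_classical}. The deformation argument is in Section~\ref{sec_deform}, which ends with a uniqueness result for the inverse problem with a single incident wave. Section~\ref{sec_examples} constructs the non-scattering media, using a result on an ordinary differential equation that is proved in Section~\ref{sec_ode}.

\section{Preliminaries}\label{sec_prelim}

\noindent
Let $(E^i,H^i)$ be an incident wave. The scattered wave $(e,h)=(E-E^i,H-H^i)$ is a locally square integrable solution of
\begin{equation}\label{eq_scattered}
\curl e=i\omega\big(\mu h+(\mu-1)H^i\big),\qquad
\curl h=-i\omega\big(\eps e+(\eps-1)E^i\big)
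\end{equation}
that satisfies the Silver--M\"uller radiation condition. The medium does not scatter the incident wave if there is such a solution whose far-field pattern is zero. In that case $e=h=0$ outside of $D$, by Rellich's lemma and analyticity \cite[Chapter~6]{CK}. Only the following local consequence will be used.

\begin{definition}
A medium is \emph{locally non-scattering} if, in some ball $B$ centred at the origin, there are a non-zero solution $(E^i,H^i)$ of the free Maxwell equations and a solution $e,h\in L^2(B)$ of \eqref{eq_scattered} that vanishes in $B\setminus D$.
\end{definition}

We write $B_r$ for the ball of radius $r$ about the origin, $\hat x=x/|x|$, and $\nabla_S$ for the gradient on $\Sp$. Dot and cross products are bilinear. The usual spherical harmonics are denoted by $Y_\ell^k$, $|k|\leq\ell$. For $N\geq0$ let
\begin{align*}
\mathcal F_N&=\{F\colon\R^3\to\C^3\;:\;F\text{ a homogeneous polynomial of degree }N,\ \Delta F=0,\ \dv F=0\},\\
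\mathcal U_N&=\operatorname{span}\{U_k\;:\;|k|\leq N+1\},\qquad U_k(x)=|x|^{-N-2}\,Y^k_{N+1}(\hat x).
\end{align*}
The functions in $\mathcal U_N$ are harmonic away from the origin. An incident field $E^i$ is real analytic, divergence free, and solves $\Delta E^i=-\omega^2E^i$. So if it vanishes exactly to order $N$ at the origin, its lowest order Taylor term lies in $\mathcal F_N$.

The next lemma will control the scattered wave near the vertex.

\begin{lemma}\label{lem_threeball}
For all $\kappa,\delta>0$ there is a constant $M$ such that
\[
\|u\|_{L^2(B_1)}\leq\delta\|u\|_{L^2(B_2)}+M\big(\|\curl u\|_{H^{-1}(B_2)}+\|\dv u\|_{H^{-1}(B_2)}\big)
\]
whenever $u\in L^2(B_2;\C^3)$ vanishes on a subset of $B_1$ of measure at least $\kappa$.
\end{lemma}

\begin{proof}
Otherwise there are such fields $u_j$ with $\|u_j\|_{L^2(B_1)}=1$ and $\|u_j\|_{L^2(B_2)}\leq1/\delta$, whose curl and divergence tend to zero in $H^{-1}(B_2)$. A subsequence converges weakly to a field $u$ with $\curl u=0$ and $\dv u=0$. In particular $u$ is harmonic in $B_2$.

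By the Fourier transform,
\[
\|v\|_{L^2(\R^3)}\lesssim\|\curl v\|_{H^{-1}(\R^3)}+\|\dv v\|_{H^{-1}(\R^3)}+\|v\|_{H^{-1}(\R^3)}.
\]
Take $v=\zeta(u_j-u)$, where $\zeta\in C_c^\infty(B_2)$ equals $1$ on $B_1$. The right-hand side tends to zero by Rellich's compactness theorem, so $u_j\to u$ in $L^2(B_1)$. Hence $u\neq0$, while $u$ vanishes on a set of measure at least $\kappa$. This is impossible for a real analytic field.
\end{proof}

\section{The limit problem at the vertex}\label{sec_limit}

\noindent
In this section we show that a locally non-scattering corner gives a solution of a static problem in the infinite cone. The equations \eqref{eq_Maxwell} are invariant under
\begin{equation}\label{eq_duality}
(E,H,\eps,\mu)\mapsto(H,-E,\mu,\eps),
\end{equation}
and so is the class of magnetodielectric corners.

\begin{proposition}\label{prop_limit}
Suppose that a locally non-scattering medium has the dielectric or magnetodielectric corner $C$. After applying \eqref{eq_duality} if needed in the latter case, the following holds. There are $N\geq0$, a non-zero $F\in\mathcal F_N$, and a field $e_0$ that vanishes outside of $C$, such that $\|e_0\|_{L^2(B_R)}\lesssim R^{N+3/2}$ for all $R>0$ and
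\begin{equation}\label{eq_limit}
\curl e_0=0,\qquad\dv J=0,\qquad\text{where}\quad J=\eps_*e_0+(\eps_*-1)\chi_CF,
\end{equation}
in $\R^3$. In addition:
\begin{enumerate}[(i)]
\item If the corner is magnetodielectric, then $\curl F=0$.
\item If the corner is dielectric, then $\curl h_0=-i\omega J$ and $\dv h_0=0$ for some field $h_0$ with $\|h_0\|_{L^2(B_R)}\lesssim R^{N+5/2}$ for all $R>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a dielectric corner let $N$ be the order of vanishing of $E^i$ at the origin. For a magnetodielectric corner let it be the smaller of the orders of $E^i$ and $H^i$. By \eqref{eq_duality} we may assume that it is attained by $E^i$. Let $F\in\mathcal F_N$ be the lowest order term of $E^i$. In the magnetodielectric case $\curl E^i=i\omega H^i=O(|x|^N)$, which proves (i). In both cases
\[
(\eps-1)E^i=O(|x|^N),\qquad(\mu-1)H^i=O(|x|^N)
\]
near the origin.

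Write $u_r(x)=u(rx)$ and $m(r)=\|e_r\|_{L^2(B_1)}+\|h_r\|_{L^2(B_1)}$. Taking the divergence of \eqref{eq_scattered} gives
\begin{align*}
\eps_*\dv e&=-\dv\big((\eps-\eps_*)e+(\eps-1)E^i\big),\\
\mu_*\dv h&=-\dv\big((\mu-\mu_*)h+(\mu-1)H^i\big).
\end{align*}
The fields $e$ and $h$ vanish outside of $D$, and $\eps\to\eps_*$ and $\mu\to\mu_*$ in $D$. Together with \eqref{eq_scattered} this bounds the $H^{-1}(B_2)$ norms of the curl and the divergence of $e_r$ and $h_r$ by $o(1)\,m(2r)+O(r^N)$ as $r\to0$. The complement of $C$ has positive measure, so $|B_1\setminus(D/r)|$ is bounded from below for small $r$. Lemma~\ref{lem_threeball} with a small enough $\delta$ now gives
\[
m(r)\leq2^{-N-1}m(2r)+O(r^N)
\]
for all small $r$. By iteration, $m(r)\lesssim r^N$.

In the dielectric case we have, near the origin, $\dv h=0$ and $\|\curl h_r\|_{L^2(B_2)}\lesssim r^{N+1}$. The same lemma gives
\[
\|h_r\|_{L^2(B_1)}\leq2^{-N-2}\|h_{2r}\|_{L^2(B_1)}+O(r^{N+1}),
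\]
and hence $\|h_r\|_{L^2(B_1)}\lesssim r^{N+1}$.

It follows that along some sequence $r\to0$ the fields $r^{-N}e_r$ converge weakly in $L^2_{\mathrm{loc}}(\R^3)$ to a field $e_0$. In the dielectric case we can also arrange that $r^{-N-1}h_r$ converges weakly to some $h_0$. The limits satisfy the stated bounds. Since $\chi_{D/r}\to\chi_C$, the field $e_0$ vanishes outside of $C$, and $r^{-N}(\eps e+(\eps-1)E^i)_r$ converges weakly to $J$. Finally $\curl(r^{-N}e_r)=O(r)$ in $L^2_{\mathrm{loc}}$. Passing to the limit in the equations proves \eqref{eq_limit} and (ii).
\end{proof}

\section{Admissible cones always scatter}\label{sec_adm}

\noindent
We now turn the limit problem into an orthogonality condition on the sphere. To the two types of corners we attach the finite dimensional spaces
\begin{align*}
\mathcal F_N^{\md}&=\{F\in\mathcal F_N\;:\;\curl F=0\},&
\mathcal W_N^{\md}&=\{\nabla U\;:\;U\in\mathcal U_N\},\\
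\mathcal F_N^{\di}&=\mathcal F_N,&
\mathcal W_N^{\di}&=\operatorname{span}\{\nabla U\times b\;:\;U\in\mathcal U_N,\ b\in\C^3\}.
\end{align*}
The test fields $W\in\mathcal W_N^{\md}\cup\mathcal W_N^{\di}$ are harmonic and homogeneous of degree $-N-3$. Their components are thus spherical harmonics of degree $N+2$ on $\Sp$, while those of $F\in\mathcal F_N$ have degree $N$. The following is the analogue of the admissible medium cones of \cite{BP}.

\begin{definition}\label{def_adm}
Let $\bullet$ stand for $\md$ or $\di$. A cone $C$ is \emph{$\bullet$-admissible} if for every $N\geq0$ and every non-zero $F\in\mathcal F_N^\bullet$ there is a $W\in\mathcal W_N^\bullet$ with
\[
\int_{C\cap\Sp}F\cdot W\,dS\neq0 .
\]
\end{definition}

\begin{lemma}\label{lem_complement}
A cone is $\bullet$-admissible if and only if its complement is.
\end{lemma}

\begin{proof}
Spherical harmonics of different degrees are orthogonal, so $\int_{\Sp}F\cdot W\,dS=0$.
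\end{proof}

\begin{theorem}\label{thm_adm}
A medium cannot be locally non-scattering if it has a magnetodielectric corner that is $\md$-admissible, or a dielectric corner that is $\di$-admissible. In particular admissible cones always scatter as corners of the corresponding type.
\end{theorem}

\begin{proof}
Suppose the contrary, and take $N,F,e_0,J$ and $h_0$ from Proposition~\ref{prop_limit}. Then $F\in\mathcal F_N^\bullet$. Let $W=\nabla U$ in the magnetodielectric case and $W=\nabla U\times b$ in the dielectric case, where $U\in\mathcal U_N$ and $b\in\C^3$.

For small $\delta>0$ choose a smooth radial function $0\leq\eta\leq1$ that equals $1$ for $\delta\leq|x|\leq1/\delta$, is supported in $\delta/2<|x|<2/\delta$, and satisfies $|\nabla\eta|\lesssim1/|x|$. Its gradient is supported in two dyadic annuli. The bounds of Proposition~\ref{prop_limit} therefore give
\begin{equation}\label{eq_O1}
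\int(|e_0|+|J|)\,|x|^{-N-2}|\nabla\eta|\,dx=O(1),\qquad
\int|h_0|\,|x|^{-N-3}|\nabla\eta|\,dx=O(1)
\end{equation}
as $\delta\to0$, the second one in the dielectric case.

In both cases $W=\curl A$ away from the origin, with $A$ homogeneous of degree $-N-2$. Indeed, one can take $A=(N+1)^{-1}x\times\nabla U$ and $A=Ub$, respectively. Since $\curl e_0=0$,
\[
\int\eta\,e_0\cdot W\,dx=-\int e_0\cdot(\nabla\eta\times A)\,dx=O(1).
\]
The same bound holds with $J$ in place of $e_0$. In the magnetodielectric case this follows from $\dv J=0$, because
\[
\int\eta\,J\cdot\nabla U\,dx=-\int U\,J\cdot\nabla\eta\,dx=O(1).
\]
In the dielectric case $\curl W=\nabla(b\cdot\nabla U)$, as $U$ is harmonic. Using $\dv h_0=0$ we get
\[
-i\omega\int\eta\,J\cdot W\,dx=\int h_0\cdot\curl(\eta W)\,dx
=\int h_0\cdot\big(\nabla\eta\times W-(b\cdot\nabla U)\nabla\eta\big)\,dx=O(1).
\]
The definition of $J$ and the homogeneity of $F\cdot W$ now give
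\[
(\eps_*-1)\int_0^\infty\eta(r)\,\frac{dr}r\ \int_{C\cap\Sp}F\cdot W\,dS=\int\eta\,(J-\eps_*e_0)\cdot W\,dx=O(1).
\]
The radial integral is at least $2\log(1/\delta)$, and $\eps_*\neq1$. So the integral over $C\cap\Sp$ is zero for all $W\in\mathcal W_N^\bullet$, and $C$ is not admissible.
\end{proof}

\section{Circular and polyhedral cones}\label{sec_classical}

\noindent
Here we prove the sufficiency of the conditions in parts (i) and (ii) of Theorem~\ref{thm_classical}. Note that $\mathcal F_N^{\md}$ consists of the gradients of the homogeneous harmonic polynomials of degree $N+1$.

\begin{proposition}\label{prop_circular}
A circular cone is $\md$-admissible if and only if none of the functions $p_{\ell k}(\vartheta)=P_\ell^k(\cos\vartheta)$, $\ell\geq1$, $0\leq k\leq\ell$, has a zero or a critical point at $\vartheta_0$.
\end{proposition}

\begin{proof}
Let $\ell=N+1$ and $\Omega=C\cap\Sp$. Let $F=\nabla(|x|^\ell Y)$ and $W=\nabla(|x|^{-\ell-1}Y')$, where $Y$ and $Y'$ are spherical harmonics of degree $\ell$. Green's formula gives
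\[
\int_\Omega F\cdot W\,dS=\int_\Omega\big(\nabla_SY\cdot\nabla_SY'-\ell(\ell+1)YY'\big)\,dS=\int_{\p\Omega}Y'\,\p_\vartheta Y\,ds .
\]
For $Y=Y_\ell^k$ and $Y'=\overline{Y_\ell^j}$ these integrals form a diagonal matrix. Its diagonal entries are non-zero multiples of $p_{\ell|k|}(\vartheta_0)\,p_{\ell|k|}'(\vartheta_0)$.
\end{proof}

\noindent
For polyhedral cones it is easier to work with the limit problem itself.

\begin{proposition}\label{prop_polyhedral}
Let $C$ be a polyhedral cone whose reflection group $G$ is dense in $O(3)$. Then no medium with the magnetodielectric corner $C$ is locally non-scattering.
\end{proposition}

\begin{proof}
Otherwise Proposition~\ref{prop_limit} applies with $F=\nabla P$, where $P\neq0$ is a homogeneous harmonic polynomial of positive degree. Write $\eps_*e_0=(1-\eps_*)\nabla w$ with $w\in H^1_{\mathrm{loc}}(\R^3)$. Then $\nabla w=0$ outside of $C$, and
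\[
\Delta w=\dv(\chi_C\nabla P)\qquad\text{in }\R^3.
\]
In particular $w$ is harmonic in $C$.

Fix a face, and split $P=P_e+P_o$ into its even and odd parts with respect to the plane of that face. Consider a small ball centred at an interior point of the face. There $\dv(\chi_C\nabla P_e)=0$ and $\chi_C\nabla P_o=\nabla(\chi_CP_o)$. So $w-\chi_CP_o$ is harmonic in the ball. It is constant in one half of the ball, hence in all of it. As $C$ is connected, $\nabla w=\nabla P_o$ throughout $C$.

Thus $P_o$, and with it $P_e$, is the same polynomial for all faces. It follows that $P_e\circ g=P_e$ and $P_o\circ g=(\det g)P_o$ for all $g\in G$, and by density for all $g\in O(3)$. So $P$ is invariant under rotations. This is impossible for a non-zero homogeneous harmonic polynomial of positive degree.
\end{proof}

\begin{example}
Suppose that two non-parallel edges of $C$ have dihedral angles that are irrational multiples of $\pi$. Then the closure of $G$ contains all rotations about two different axes, as well as a reflection, so it equals $O(3)$. The vertex of a regular tetrahedron, with the dihedral angles $\arccos(1/3)$, is such a cone.
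\end{example}

\section{A deformation argument for arbitrary cones}\label{sec_deform}

\noindent
In this section we finish the proof of Theorem~\ref{thm_main}. When $t$ is small, the integrals over $C_t\cap\Sp$ only see the fields near the north pole, so we begin by describing them there.

Let $V\neq0$ be a real analytic homogeneous vector field on $\R^3\setminus\{0\}$. Its \emph{leading term} is the first non-zero homogeneous term in the Taylor series of $y\mapsto V(y,1)$ at $y=0$. The degree of that term is the \emph{order} of $V$. Euler's identity expresses $\p_3V(y,1)$ as a multiple of $V(y,1)$ minus $y\cdot\nabla_yV(y,1)$. Hence
\begin{equation}\label{eq_Euler}
\text{differentiation in $x_3$ does not lower the order of vanishing at $y=0$.}
\end{equation}
The same applies to scalar functions. We write $z=y_1+iy_2$, and $\mathbf e_1,\mathbf e_2,\mathbf e_3$ for the standard basis.

\begin{lemma}\label{lem_leading}
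If $F\in\mathcal F_N^\bullet$ is non-zero and has the leading term $f$, then some $W\in\mathcal W_N^\bullet$ has the leading term $\overline f$.
\end{lemma}

\begin{proof}
Let $s$ be the order of $F$. Then $s\leq N$, since $F(y,1)$ is a polynomial of degree at most $N$. By \eqref{eq_Euler}, the lowest order terms of the equations $\Delta F=0$ and $\dv F=0$ are
\[
\Delta_yf=0,\qquad\p_1f_1+\p_2f_2=0 .
\]
So $f_3$ is harmonic, and $(f_1,f_2)=(\p_2\psi,-\p_1\psi)$ for a homogeneous polynomial $\psi$ whose Laplacian is constant. Since $(\p_2,-\p_1)z^k=i\nabla_yz^k$, the field $f$ is a linear combination of
\begin{equation}\label{eq_list}
(\nabla_yz^{s+1},0),\quad(\nabla_y\bar z^{s+1},0),\quad z^s\mathbf e_3,\quad\bar z^s\mathbf e_3,\quad\text{and, if $s=1$,}\quad(y_2,-y_1,0).
\end{equation}
If also $\curl F=0$, we get in the same way that $\p_1f_2=\p_2f_1$ and $\nabla_yf_3=0$. Then only the first two fields in \eqref{eq_list} can appear, together with $\mathbf e_3$ if $s=0$. Both lists are invariant under complex conjugation. It is therefore enough to realize each field on them as a leading term of a test field.

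Below $c$ denotes various non-zero constants. For $1\leq k\leq N+1$ the formula for the spherical harmonics gives
\[
U_k(y,1)=cz^k+O(|y|^{k+2}),\qquad U_{-k}(y,1)=c\bar z^k+O(|y|^{k+2}).
\]
Take $k=s+1$. By \eqref{eq_Euler}, the fields $\nabla U_k$ and $\nabla U_k\times\mathbf e_3$ have leading terms of the form $c(\nabla_yz^{s+1},0)$. The field $\nabla U_k\times\mathbf e_1=(0,\p_3U_k,-\p_2U_k)$ has the leading term $cz^s\mathbf e_3$. The function $U_{-k}$ gives the conjugate fields.

Finally, $U_0(y,1)$ is radial in $y$, and $U_0(0,x_3)=cx_3^{-N-2}$ for $x_3>0$. So $\nabla U_0$ has the leading term $c\mathbf e_3$. Moreover $\Delta_yU_0=-\p_3^2U_0\neq0$ at $(0,1)$, so that $\nabla U_0\times\mathbf e_3$ has the leading term $c(y_2,-y_1,0)$.
\end{proof}

\begin{proposition}\label{prop_deform}
Let $C_t$ be as in \eqref{eq_Ct}. For all but countably many $t>0$, the cone $C_t$ is both $\md$-admissible and $\di$-admissible.
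\end{proposition}

\begin{proof}
Fix $N$ and $\bullet$. The order of vanishing at the north pole defines a filtration of $\mathcal F_N^\bullet$. Choose a basis $F_1,\dots,F_n$ adapted to it. Then the leading terms $f_1,\dots,f_n$ are linearly independent. Denote their degrees by $s_1,\dots,s_n$. By Lemma~\ref{lem_leading} there are $W_j\in\mathcal W_N^\bullet$ with the leading terms $\overline{f_j}$. Let $\sigma$ be the area element of $\Phi$, so that $\sigma(0)=1$, and define
\[
I_{jk}(t)=\int_{C_t\cap\Sp}F_j\cdot W_k\,dS=t^2\int_K(F_j\cdot W_k)(\Phi(ty))\,\sigma(ty)\,dy,\qquad
\mathcal D_N^\bullet(t)=\det\big(I_{jk}(t)\big).
\]
The last integrand is a real analytic function of $ty\in\R^2$, and $K$ is compact. So $\mathcal D_N^\bullet$ extends to a real analytic function of $t\in\R$.

For both choices of $\Phi$, the point $\Phi(y)$ near the north pole equals $(1+O(|y|^2))\,(y+O(|y|^3),1)$. By homogeneity, as $t\to0$,
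\[
I_{jk}(t)=t^{2+s_j+s_k}\Big(\int_Kf_j\cdot\overline{f_k}\,dy+O(t)\Big).
\]
Taking the powers of $t$ out of the rows and the columns gives
\[
\mathcal D_N^\bullet(t)=t^{2n+2(s_1+\dots+s_n)}\Big(\det\Big(\int_Kf_j\cdot\overline{f_k}\,dy\Big)+O(t)\Big).
\]
A non-zero polynomial cannot vanish on a set of positive area. Hence the $f_j$ are linearly independent in $L^2(K)$, and their Gram determinant is positive. Thus $\mathcal D_N^\bullet$ is not identically zero, and it has at most countably many zeros.

If $t$ is not a zero of any of the countably many functions $\mathcal D_N^\bullet$, then no non-zero $F\in\mathcal F_N^\bullet$ is orthogonal to all the $W_k$ on $C_t\cap\Sp$. So $C_t$ is admissible in both senses.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_classical}(iii)]
Fix $N$ and $\bullet$. The spaces $\mathcal F_N^\bullet$ and $\mathcal W_N^\bullet$ have bases whose restrictions to $\Sp$ are given by polynomials with rational coefficients. The integral of such a polynomial over the cap $\{\vartheta<\vartheta_0\}$ is $\pi$ times a polynomial in $\cos\vartheta_0$ with rational coefficients. By Proposition~\ref{prop_deform}, with $K$ a disc centred at the origin, the matrix of the integrals of $F\cdot W$ has rank $\dim\mathcal F_N^\bullet$ for some $\vartheta_0$. So one of its minors of that size is a power of $\pi$ times a non-zero rational polynomial in $\cos\vartheta_0$. It cannot vanish when $\cos\vartheta_0$ is transcendental. The claim follows from Theorem~\ref{thm_adm}.
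\end{proof}

\noindent
Since our results are local, the argument of Hu, Salo and Vesalainen \cite{HSV} turns them into a uniqueness theorem.

\begin{corollary}
Consider two media whose sets $D_1$ and $D_2$ are convex polyhedra. Assume that each medium has, at each of its vertices, a corner covered by Theorem~\ref{thm_adm} or Proposition~\ref{prop_polyhedral}. If the far-field patterns agree for one entire incident wave, then $D_1=D_2$.
\end{corollary}

\begin{proof}
Otherwise one of the polyhedra, say $D_1$, has a vertex outside of the other. Every point outside of $D_1\cup D_2$ is joined to infinity by a ray that avoids both sets. So the two total fields agree outside of $D_1\cup D_2$ by Rellich's lemma. Near the vertex, the second total field solves the free equations. It is not zero there. If it were, it would vanish outside of $D_2$, and the entire incident wave would be radiating and hence zero. Using this field as $(E^i,H^i)$, we see that the first medium is locally non-scattering at the vertex, which is a contradiction.
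\end{proof}

\section{Corners that do not scatter}\label{sec_examples}

\noindent
In this section we prove Theorem~\ref{thm_invisible} and the remaining parts of Theorem~\ref{thm_classical}. By scaling we may take $\omega=1$. Let $C$ be a circular or polyhedral cone, $\Omega=C\cap\Sp$, and $D=\overline C\cap\overline{B_R}$. We use the classical transverse magnetic fields of a radial medium.

Let $Y\neq0$ be a spherical harmonic of degree $\ell\geq1$, and put $\lambda=\ell(\ell+1)$ and $r=|x|$. For functions $g(r)$ and $a(r)>0$ define
\begin{equation}\label{eq_TM}
H=\frac gr\,\hat x\times\nabla_SY,\qquad E=-ia\Big(\frac{\lambda g}{r^2}\,Y\hat x+\frac{g'}r\,\nabla_SY\Big).
\end{equation}
A direct computation gives $\curl H=-iE/a$ and
\[
\curl E=-\frac ir\Big((ag')'-\frac{\lambda ag}{r^2}\Big)\hat x\times\nabla_SY.
\]
So \eqref{eq_TM} solves \eqref{eq_Maxwell} with $\eps=1/a$ and $\mu=\mu(r)$ when
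\begin{equation}\label{eq_radial}
(ag')'-\lambda ag/r^2+\mu g=0 .
\end{equation}
For $a=\mu=1$ we take $g=f$, where $f(r)=rj_\ell(r)$ and $j_\ell$ is the spherical Bessel function. The resulting field is a Herglotz wave \cite[Chapter~6]{CK}, and it will be our incident wave. We have
\begin{equation}\label{eq_f}
f''=(\lambda/r^2-1)f,\qquad f(r)\sim cr^{\ell+1}\quad\text{as }r\to0,\quad c>0.
\end{equation}
Let $R_1$ and $R_2$ be the first positive zeros of $f'$ and $f$. By \eqref{eq_f}, $\sqrt\lambda<R_1<R_2$, and $f$ increases on $[0,R_1]$ and decreases on $[R_1,R_2]$.

Define the total field to be \eqref{eq_TM} in $D$ and the incident wave outside of $D$. In the cases below it is bounded and piecewise smooth. It solves \eqref{eq_Maxwell} in $\R^3$ if \eqref{eq_radial} holds on $(0,R)$ and the tangential components agree on the smooth parts of $\p D$. The scattered wave then vanishes outside of $D$. Let $\nu$ and $\tau$ be the unit normal and the unit tangent of $\p\Omega$ in $\Sp$. By \eqref{eq_TM}, the tangential components agree if
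\begin{gather}
(g-f)\,\p_\nu Y=0,\quad(ag-f)\,Y=0,\quad(ag'-f')\,\p_\tau Y=0\qquad\text{on }(0,R)\times\p\Omega,\label{eq_side}\\
g(R)=f(R),\qquad a(R)g'(R)=f'(R).\label{eq_cap}
\end{gather}

\begin{proposition}\label{prop_nodal}
If $Y=0$ on $\p\Omega$ or $\p_\nu Y=0$ on $\p\Omega$, then $C$ does not always scatter as a magnetodielectric corner. In the first case it does not always scatter as a dielectric corner either. The media can be chosen with positive $\eps$ and $\mu$.
\end{proposition}

\begin{proof}
Let $\mu=a\neq1$ be a positive constant. Then every multiple of $f$ solves \eqref{eq_radial}. If $Y=0$ on $\p\Omega$, take $g=f$ and $R=R_1$. If $\p_\nu Y=0$ on $\p\Omega$, take $g=f/a$ and $R=R_2$. In each case \eqref{eq_side} and \eqref{eq_cap} hold.

Suppose again that $Y=0$ on $\p\Omega$. With $g=f$ and $R=R_1$, the conditions \eqref{eq_side} and \eqref{eq_cap} hold for any function $a$, and \eqref{eq_radial} says that $\mu=a-a'f'/f$. Choose a smooth function $\zeta$ that equals $1$ near $0$ and vanishes near $R_1$. Put
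\[
a=1+\delta\,\zeta\,\Gamma,\qquad\Gamma(r)=\exp\int_0^r\frac{f(s)}{f'(s)}\,ds .
\]
Then $\mu=1-\delta\,\zeta'\,\Gamma f'/f$, which equals $1$ near the origin. For small $\delta\neq0$ both $a$ and $\mu$ are positive, and $\eps_*=1/(1+\delta)\neq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_classical}(i) and (ii)]
The conditions are sufficient by Theorem~\ref{thm_adm} and Propositions \ref{prop_circular} and \ref{prop_polyhedral}. If the condition in (i) fails, then Proposition~\ref{prop_nodal} applies with $Y=Y_\ell^k$.

Suppose that the reflection group $G$ in (ii) is not dense. Its closure is a proper closed subgroup of $O(3)$ other than $SO(3)$, so it has dimension at most one and does not act transitively on $\Sp$. The distance to one of its orbits is then a non-constant $G$-invariant function. For some $\ell\geq1$, the projection $Y$ of this function to the spherical harmonics of degree $\ell$ is non-zero. It is $G$-invariant, so $\p_\nu Y=0$ on every face, and Proposition~\ref{prop_nodal} applies again.
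\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_invisible}]
For (ii), let $P$ be the product of the linear forms that define the mirrors of the finite group $G$. Every polynomial that is odd under all reflections in $G$ is divisible by $P$. The polynomial $\Delta P$ is odd in this sense and has lower degree, so $\Delta P=0$. Proposition~\ref{prop_nodal} applies with $Y=P|_{\Sp}$.

For (i), take $Y=P_\ell(\cos\vartheta)$. Both $\p_\nu Y$ and $\p_\tau Y$ vanish on $\p\Omega$, so \eqref{eq_side} only asks that $ag=f$. We set
\[
R=R_2,\qquad\mu=1,\qquad\eps=e^{\phi(r)},\qquad g=e^{\phi}f,
\]
with $\phi\in C^1[0,R_2]$ to be chosen. Then $ag'=f'+\phi'f$, and \eqref{eq_cap} holds because $f(R_2)=0$. By \eqref{eq_f}, equation \eqref{eq_radial} becomes
\begin{equation}\label{eq_ode}
(f\phi')'+(e^\phi-1)f=0\qquad\text{on }(0,R_2).
\end{equation}
Proposition~\ref{prop_ode} below provides a solution with $\phi(0)\neq0$.

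The zeros of $P_\ell'$ interlace those of $P_\ell$, which become dense in $(-1,1)$ as $\ell\to\infty$ \cite[Chapter~VI]{Sz}. So the angles in the claim are dense in $(0,\pi/2)$.
\end{proof}

\section{A result on the radial equation}\label{sec_ode}

\noindent
It remains to solve \eqref{eq_ode}. The equation is singular at both ends of the interval. We shoot from the two ends to the point $R_1$, and compare how often the two families of solutions wind around the trivial one.

\begin{proposition}\label{prop_ode}
If $\ell\geq50$, then \eqref{eq_ode} has a solution $\phi\in C^1[0,R_2]$ with $\phi(0)<0$.
\end{proposition}

\begin{proof}
For $\alpha\in\R$ consider the Volterra equation
\begin{equation}\label{eq_Volterra}
\phi(r)=\alpha+\int_0^r\frac1{f(s)}\int_0^sf(u)\big(1-e^{\phi(u)}\big)\,du\,ds,\qquad0\leq r\leq R_1 .
\end{equation}
Here $0\leq f(u)/f(s)\leq1$, so there is a unique local solution. It solves \eqref{eq_ode}, and $\phi'(0)=0$. The energy $\frac12\phi'^2+e^\phi-\phi$ has the derivative $-(f'/f)\phi'^2\leq0$. So the solution $\phi_\alpha$ exists on all of $[0,R_1]$, and it depends differentiably on $\alpha$ in $C^1[0,R_1]$.

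The function $f$ also increases when we move from $R_2$ to $R_1$. The same argument thus gives solutions $\psi_\beta\in C^1[R_1,R_2]$ of \eqref{eq_ode} with $\psi_\beta(R_2)=\beta$ and $\psi_\beta'(R_2)=0$. It is enough to find $\alpha,\beta<0$ for which $\phi_\alpha$ and $\psi_\beta$ have the same Cauchy data at $R_1$.

Let $\alpha,\beta<0$. By uniqueness, neither solution vanishes at the same point as its derivative. For each of them we can therefore write
\[
(\phi,\phi')=\varrho\,(-\cos\theta,\sin\theta),\qquad\varrho>0,
\]
with $\theta$ continuous, and $\theta=0$ at the end from which we shoot. The zeros of $\phi$ are the points where $\theta\in\pi/2+\pi\mathbb Z$, and at these points $\theta'=1$. So these levels are crossed only upwards as $r$ increases. Let $\gamma_1(\alpha)$ and $\gamma_2(\beta)$ be the values of $(\varrho,\theta)$ at $R_1$ for $\phi_\alpha$ and $\psi_\beta$. These are continuous curves in the half-plane $\varrho>0$, and $\varrho\to0$ as $\alpha\to0$ or $\beta\to0$. We need three facts about them.

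Firstly, $\theta<\pi/2$ on all of $\gamma_2$, since this angle is found by going backwards from the value $0$.

Secondly, $\varrho\to\infty$ and $\theta\to0$ on both curves as the parameter tends to $-\infty$. Indeed, \eqref{eq_Volterra} gives $0\leq\phi_\alpha'(r)\leq r$ for as long as $\phi_\alpha\leq0$. Hence $\phi_\alpha\leq\alpha+R_1^2/2$ and $|\phi_\alpha'|\leq R_1$ on $[0,R_1]$ when $\alpha<-R_1^2/2$. The argument for $\psi_\beta$ is the same.

Thirdly, $\theta>5\pi/2$ on $\gamma_1$ when $\alpha$ is close to $0$. To see this, note that $\phi_\alpha/\alpha$ converges in $C^1[0,R_1]$ to the solution of $(fv')'+fv=0$ with $v(0)=1$. By \eqref{eq_f}, the function $w=f^{1/2}v$ solves
\[
w''+Qw=0,\qquad Q=\frac32-\frac{\lambda}{2r^2}+\frac{f'^2}{4f^2}.
\]
We have $Q\geq1/2$ on the interval $[\sqrt{\lambda/2},\sqrt\lambda]\subset(0,R_1)$. Its length exceeds $0.29\,\ell\geq14.5>3\sqrt2\,\pi$. By Sturm's comparison theorem $v$ has at least three zeros there, and they are simple. So $\phi_\alpha$ has at least three zeros in $(0,R_1)$ for small $|\alpha|$, which proves the third fact.

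Now let $\tilde\gamma_2$ be the curve $\gamma_2$ with $2\pi$ added to its angle. Choose $L$ large and $\delta>0$ small. On compact sets of negative parameters, $\varrho$ is bounded from above and away from zero. The three facts therefore show the following. On the line $\varrho=L$, all points of $\gamma_1$ have $\theta<\pi$ and all points of $\tilde\gamma_2$ have $\theta>\pi$. On the line $\varrho=\delta$, all points of $\gamma_1$ have $\theta>5\pi/2$ and all points of $\tilde\gamma_2$ have $\theta<5\pi/2$. Each curve contains an arc that crosses the strip $\delta\leq\varrho\leq L$. The end points of these two arcs are in opposite order on the two sides of the strip, so the arcs intersect. At an intersection the Cauchy data of $\phi_\alpha$ and $\psi_\beta$ agree, and together they form the required solution.
\end{proof}

\end{document}
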